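\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\act}{\curvearrowright}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\bs}{\backslash}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\bS}{\mathbf S}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{im}

\title[Growth tightness of products and linear groups]
{Growth tightness of products and linear groups:\\ a centralizer criterion}
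\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cashen and Tao proved that a product of cocompact actions with strongly
contracting elements is growth tight for the $L^p$ metric, $1<p\le\infty$.
They asked whether this holds for arbitrary growth tight cocompact factors.
We show that it does. We then drop the assumption that the metric is a product
metric. Let $G$ be virtually a subdirect product of acylindrically hyperbolic
groups and Zariski dense subgroups of almost simple algebraic groups. For every
geometric action of $G$, in particular for every word metric, we prove that a
quotient $G/N$ has the same growth exponent as $G$ if and only if the
centralizer of $N$ does. This characterizes the growth tight geometric actions
of direct products of such groups. It also shows that every finitely generated
Zariski dense subgroup of an almost simple algebraic group is growth tight for
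every finite generating set.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ act by isometries on a proper geodesic metric space $(X,d)$ with base
point $o$. Put $|g|=d(o,go)$ and $B(r)=\{g\in G:|g|\le r\}$. The action is
\emph{proper} if every $B(r)$ is finite, and \emph{geometric} if it is also
cocompact. The action on the Cayley graph of a finite generating set is
geometric. For a nonempty subset $A\subset G$ and a subgroup $H\le G$, set
\[
\delta_A=\limsup_{r\to\infty}\frac{\log\#(A\cap B(r))}{r},\qquad
\delta_{H\bs G}=\limsup_{r\to\infty}\frac{\log\#\{Hg:g\in B(r)\}}{r}.
\]
For a normal subgroup $N$ we write $\delta_{G/N}$ for $\delta_{N\bs G}$. The
action is \emph{growth tight} if $\delta_{G/N}<\delta_G$ for every infinite
$N\normal G$. A subgroup $H$ is \emph{confined by} a finite set $Q\subset G$
if $H\cap gQg^{-1}\neq\emptyset$ for all $g\in G$. A normal subgroup $N$ is
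confined by $\{q\}$ for any $q\in N$.

\subsection*{Previous results}
Grigorchuk and de la Harpe \cite{GH} introduced growth tightness. They proved
it for a non-abelian free group $\mathbb F$ with a free basis, and observed
that it fails for $\mathbb F\times\mathbb F$ with the standard generators. It
was proved for non-elementary hyperbolic groups by Arzhantseva and Lysenok
\cite{AL}, and for geometric actions of non-elementary groups with a strongly
contracting element by Yang \cite{Y1} and by Arzhantseva, Cashen and Tao
\cite{ACT}. Ding and Yang \cite{DY1} obtained a gap for confined subgroups in
statistically convex-cocompact actions with such an element. Recently they
proved that every finitely generated acylindrically hyperbolic group is growth
tight for every finite generating set, again with an extension to confined
subgroups \cite{DY2}.

These theorems do not apply to a product of two infinite groups, which is never
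acylindrically hyperbolic. The best result on products that I know is that of
Cashen and Tao \cite[Theorem 1.1]{CT}: if non-elementary groups
$G_1,\dots,G_n$ act geometrically on $X_1,\dots,X_n$, each with a strongly
contracting element, then $\prod G_i\act\prod X_i$ is growth tight for the
$L^p$ metric, unless $p=1$ and $n>1$. They end their paper by asking whether,
for some or all $p>1$, it suffices that each $G_i\act X_i$ be geometric and
growth tight.

\subsection*{Arbitrary factors}
Our first theorem answers this question. A norm $\nu$ on $\mathbb R^n$ is
\emph{monotone} if $\nu(x)\le\nu(y)$ whenever $|x_i|\le|y_i|$ for all $i$.

\begin{mainthm}\label{A}
For $1\le i\le n$, let $G_i$ be an infinite group acting properly on
$(X_i,d_i)$. Assume for each $i$ that either
\begin{enumerate}
\item[(a)] the action is cocompact, or
\item[(b)] $G_i$ is not virtually cyclic, has a strongly contracting element,
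and has finite growth exponent.
\end{enumerate}
Let $G=\prod G_i$ act on $X=\prod X_i$ with the metric $\nu(d_1,\dots,d_n)$,
where $\nu$ is a monotone norm. This action is growth tight if and only if, for
every $i$, the action $G_i\act X_i$ is growth tight and
$\delta_{G/G_i}<\delta_G$.

For the $L^p$ metric with $1<p\le\infty$, the product action is growth tight if
and only if every factor action is.
\end{mainthm}

\subsection*{Arbitrary metrics}
A general word metric on a product is not a product metric, and
Theorem~\ref{A} says nothing about it. Our main results cover all geometric
actions. Call a group \emph{basic} if it is
\begin{itemize}
\item acylindrically hyperbolic, or
\item a finitely generated Zariski dense subgroup of a connected almost simple
linear algebraic group over an algebraically closed field of any
characteristic.
\end{itemize}
Here \emph{almost simple} means non-abelian with every proper closed normal
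subgroup finite. No discreteness is assumed.

Let $\cC$ be the class of infinite finitely generated groups with a finite
index normal subgroup that is a subdirect product of finitely many basic
groups. (A subdirect product is a subgroup of the direct product that surjects
onto each factor.) This class is closed under finite direct products. It
contains every infinite finitely generated linear group with no infinite
solvable normal subgroup (Lemma~\ref{linearC}).

\begin{mainthm}[Centralizer criterion]\label{B}
Let $G\in\cC$. For every geometric action of $G$ and every $N\normal G$,
\[
\delta_{G/N}=\delta_G\quad\Longleftrightarrow\quad\delta_{C_G(N)}=\delta_G ,
\]
where $C_G(N)$ is the centralizer of $N$.
\end{mainthm}

A basic group $\Gamma$ has a largest finite normal subgroup $\Phi(\Gamma)$. In
the acylindrically hyperbolic case this is proved in \cite{DGO}. In the linear
case it is the intersection of $\Gamma$ with the centre of the algebraic group.

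\begin{mainthm}\label{C}
Let $G=G_1\times\dots\times G_n$ with $n\ge1$ and each $G_i$ basic, and put
$K_i=\prod_{j\ne i}G_j$. For every geometric action of $G$, the following are
equivalent.
\begin{enumerate}
\item[(i)] The action is growth tight.
\item[(ii)] $\delta_{G/G_i}<\delta_G$ for every $i$.
\item[(iii)] $\delta_{K_i}<\delta_G$ for every $i$.
\item[(iv)] For every finite $Q\subset G\setminus\prod_i\Phi(G_i)$ there is
$\kappa>0$ such that $\delta_{H\bs G}\le\delta_G-\kappa$ for all subgroups $H$
confined by $Q$.
\end{enumerate}
\end{mainthm}

Thus, for every generating set, the only obstruction to growth tightness is the
one found by Grigorchuk and de la Harpe: an entire factor can be killed without
lowering the exponent.

\begin{maincor}\label{D}
A finitely generated Zariski dense subgroup of a connected almost simple
algebraic group is growth tight for every geometric action, and so for every
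finite generating set. It also has the uniform gap \textup{(iv)} for confined
subgroups.
\end{maincor}

An example is the group $E_3(\mathbb Z[t])$ generated by elementary matrices.
It has many infinite proper quotients, and it is not acylindrically hyperbolic
\cite{Mi}.

Cashen and Tao used their theorem to find a growth tight generating set of
$\mathbb F\times\mathbb F$, answering a question from \cite{GH}. This extends
to all of $\cC$.

\begin{maincor}\label{E}
Every group in $\cC$ is growth tight for some finite generating set.
\end{maincor}

For word metrics on a single acylindrically hyperbolic group, the gaps for
normal and confined subgroups are due to Ding and Yang \cite{DY2}, who also
note that their proof applies to some other orbit metrics. For these groups we
contribute only a different, short proof. To my knowledge, Theorem~\ref{A} is
new beyond the setting of \cite{CT}, Theorems~\ref{B} and~\ref{C} are new
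already for $\mathbb F\times\mathbb F$, and Corollary~\ref{D} was not known
without a further hypothesis such as acylindrical hyperbolicity.

\subsection*{Method and credits}
Theorem~\ref{A} follows from a commutator argument and the fact that central
subgroups carry no exponential growth (Section~\ref{s:product}). For the other
results we insert short elements along a geodesic to produce many short
elements in one coset. This strategy comes from \cite{DY1} and its appendix by
Ding and Liu. The difficulty is to show that the insertions give many distinct
elements, since we have no control over geodesics. We do not try to recover the
insertions from their product. Instead we show that the conjugates of a
suitable finite set by \emph{any} given infinite set expand all finite subsets
of the group by an arbitrarily large factor (Section~\ref{s:wide}). This is in
the spirit of Powers' averaging argument \cite{Po}. Expansion factors multiply,
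while the cost of an insertion stays fixed. A compactness argument turns this
into a growth gap (Section~\ref{s:count}).

For a geometric action we always fix $D$ such that every point of $X$ is within
distance $D$ of $Go$.

\section{Product metrics}\label{s:product}

The next lemma is a version for growth exponents of an argument showing that
(FC-)central extensions preserve subexponential growth; see
\cite[Lemma 3.1]{Zh}.

\begin{lemma}\label{central}
Let $G$ act geometrically. Then $\delta_G$ is finite and is a true limit. If
$Z\normal G$ and $[G,Z]$ is finite, then $\delta_{G/Z}=\delta_G$.
\end{lemma}

\begin{proof}
Let $V(r)$ be the number of cosets of $Z$ that meet $B(r)$. Fix $r>0$. Let
$T\subset B(r+2D)$ be a set of representatives of the cosets that meet
$B(r+2D)$, and let $Z\cap B(2r+4D)=\{z_1,\dots,z_m\}$. Every element of
$B(r+2D)$ has the form $tz_j$ with $t\in T$.

Cutting a geodesic into $k$ equal parts shows that $B(kr)\subset B(r+2D)^k$.
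Since $Z$ is central modulo $[G,Z]$, every element of $B(kr)$ lies in a set
\[
t_1\cdots t_k\,z_1^{a_1}\cdots z_m^{a_m}\,[G,Z],\qquad t_i\in T,\quad 0\le a_j\le k.
\]
Hence $\#B(kr)\le V(r+2D)^k\,(k+1)^m\,\#[G,Z]$. Letting $k\to\infty$ gives
$\delta_G\le\frac1r\log V(r+2D)<\infty$. Therefore
\[
\delta_G\le\liminf_{r\to\infty}\tfrac1r\log V(r)\le\delta_{G/Z}\le\delta_G .
\]
The case $Z=1$ gives the first assertion.
\end{proof}

Now take the setting of Theorem~\ref{A}, and let $\delta_i$ be the exponent of
$G_i\act X_i$. It is a finite true limit, by Lemma~\ref{central} in case (a)
and by \cite[Theorem B(1)]{Y2} in case (b). Let $\nu^*$ be the norm dual to
$\nu$, and put
\[
\psi_i(t)=\nu^*(\delta_1,\dots,\delta_{i-1},t,\delta_{i+1},\dots,\delta_n).
\]
For $L^p$ norms the following computation is \cite[Proposition 5.1]{CT}.

\begin{lemma}\label{dual}
If $M\normal G_i$ is regarded as a normal subgroup of $G$, then
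$\delta_{G/M}=\psi_i(\delta_{G_i/M})$, where $\delta_{G_i/M}$ is computed in
$X_i$. In particular, $\delta_G=\psi_i(\delta_i)$ and
$\delta_{G/G_i}=\psi_i(0)$.
\end{lemma}

\begin{proof}
Let $V$ and $V_i$ be the ball counting functions of $G/M$ and $G_i/M$. For
$j\ne i$ let $V_j$ be that of $G_j$. Let $a_j$ be the exponent of $V_j$, and
$a=(a_1,\dots,a_n)$.

Rounding lengths up to integers gives $V(r)\le\sum_x\prod_jV_j(x_j)$, where $x$
runs over the non-negative integer vectors with $\nu(x)\le r+\nu(1,\dots,1)$.
The number of terms is polynomially bounded in $r$. For each $\eta>0$ there is
$C$ with $V_j(t)\le Ce^{(a_j+\eta)t}$ for all $j$ and $t\ge0$. So
$\delta_{G/M}\le\nu^*(a_1+\eta,\dots,a_n+\eta)$, and we let $\eta\to0$.

Conversely, choose a non-negative vector $x$ with $\nu(x)\le1$ and
$\sum a_jx_j=\nu^*(a)$. Then $V(r)\ge\prod_jV_j(x_jr)$. Every $a_j$ with
$j\ne i$ is a true limit, so $\delta_{G/M}\ge\sum a_jx_j$.
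\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Suppose the product action is growth tight. Then $\delta_{G/G_i}<\delta_G$. For
infinite $M\normal G_i$, Lemma~\ref{dual} gives
$\psi_i(\delta_{G_i/M})<\psi_i(\delta_i)$, so $\delta_{G_i/M}<\delta_i$.

Conversely, suppose each factor action is growth tight and
$\psi_i(0)<\psi_i(\delta_i)$ for all $i$. Since $\psi_i$ is convex,
$\psi_i(t)<\psi_i(\delta_i)$ for $0\le t<\delta_i$. Let $N\normal G$ be
infinite. Choose $i$ so that the projection $Z$ of $N$ to $G_i$ is infinite,
and put
\[
M=[G_i,Z]=[G_i,N]\le N\cap G_i .
\]
Then $M\normal G_i$, and we claim that $M$ is infinite. In case (a), if $M$
were finite, Lemma~\ref{central} would give $\delta_{G_i/Z}=\delta_i$, contrary
to growth tightness of $G_i\act X_i$. In case (b), $G_i$ is acylindrically
hyperbolic by \cite[Theorems H and I]{BBF}, and the claim is a standard fact
that is reproved in Corollary~\ref{comm} below. Hence
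\[
\delta_{G/N}\le\delta_{G/M}=\psi_i(\delta_{G_i/M})<\psi_i(\delta_i)=\delta_G .
\]

Finally, let $\nu$ be the $L^p$ norm with $p>1$. Then $\nu^*$ is an $L^q$ norm
with $q<\infty$, so $\psi_i$ is strictly increasing on $[0,\infty)$. Growth
tightness of $G_i\act X_i$, applied to the normal subgroup $G_i$, gives
$\delta_i>0$. So the condition $\psi_i(0)<\psi_i(\delta_i)$ is automatic.
\end{proof}

\section{Wide sets of conjugates}\label{s:wide}

This section does not involve the action on $X$. A finite set $W\subset G$ is
\emph{$M$-expanding} if $\#(WA)\ge M\,\#A$ for every finite $A\subset G$. A
subset of $G$ is \emph{wide} if it contains an $M$-expanding set for every $M$.
For $F,P\subset G$ write
\[
F^P=\{pfp^{-1}:p\in P,\ f\in F\}.
\]

\begin{lemma}\label{formal}
\leavevmode
\begin{enumerate}
\item A conjugate of an $M$-expanding set is $M$-expanding. A set that is
$M$-expanding in a subgroup $L\le G$ is $M$-expanding in $G$.
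\item If $\phi\colon G\to\bar G$ is a homomorphism and $\phi(\Sigma)$ is wide,
then $\Sigma$ is wide.
\item A wide set is infinite, and stays wide when finitely many elements are
removed.
\item If $G$ is wide, then so is every finite index subgroup $L\le G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\#(gWg^{-1}A)=\#(Wg^{-1}A)$. For the second statement, split $A$
along the cosets $Lg$.

(2) Choose a finite $W\subset\Sigma$ with $\phi(W)$ $M$-expanding. For finite
$A\subset G$ and an integer $t\ge1$, let
$A_t=\{y\in\bar G:\#(A\cap\phi^{-1}(y))\ge t\}$. Then $\#A=\sum_t\#A_t$ and
$(WA)_t\supset\phi(W)A_t$. Summing over $t$ gives $\#(WA)\ge M\,\#A$.

(3) An $M$-expanding set has at least $M$ elements. Removing $m$ of them leaves
an $(M-m)$-expanding set.

(4) Write $G=TL$ with $T$ finite. An $M$-expanding set lies in $TW'$ for some
finite $W'\subset L$, and $W'$ is then $(M/\#T)$-expanding.
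\end{proof}

\begin{lemma}\label{pingpong}
Let $F\subset G$ be finite, let $p_1,p_2,\ldots\in P$, and let
$\Omega_1,\Omega_2,\dots$ be pairwise disjoint subsets of $G$. Suppose that for
every $i$ and every $g\in G$ there is $f\in F$ with
$p_ifp_i^{-1}g\in\Omega_i$. Then $F^P$ is wide.
\end{lemma}

\begin{proof}
Let $W=\bigcup_{i\le m}p_iFp_i^{-1}$ and let $A$ be finite. For each $i\le m$,
a single $f\in F$ works for at least $\#A/\#F$ elements of $A$. So
$\#(WA\cap\Omega_i)\ge\#A/\#F$, and $W$ is $(m/\#F)$-expanding.
\end{proof}

\begin{proposition}\label{key}
Let $\Gamma$ be basic, and let $H\le\Gamma$ be confined by a finite set
$Q\subset\Gamma\setminus\Phi(\Gamma)$. For example, $H$ may be any infinite
normal subgroup. Then for every infinite $P\subset\Gamma$ there is a finite
$F\subset H$ such that $F^P$ is wide.
\end{proposition}

We prove the two cases below, after recording a consequence.

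\begin{corollary}\label{comm}
Let $\Gamma$ be basic and let $N\normal\Gamma$ be infinite. Then $[P,N]$ is
infinite for every infinite subgroup $P\le\Gamma$. In particular,
$C_\Gamma(N)$ is finite and $N$ is not abelian.
\end{corollary}

\begin{proof}
For a suitable finite $F\subset N$, the set $F^P\subset[P,N]F$ is infinite.
\end{proof}

\subsection{The linear case}
We use the following result of Breuillard and Gelander \cite[Lemma 2.1]{BG}.
\emph{If $R$ is a finitely generated integral domain and $I\subset R$ is
infinite, then $R$ embeds in a local field in such a way that $I$ is
unbounded.} Taking singular limits of projective transformations, as in Step 2,
is a classical device of Furstenberg.

Let $\Gamma$ be finitely generated and Zariski dense in the connected almost
simple group $\bS$ over the algebraically closed field $\KK$.

\smallskip\noindent\emph{Step 1: passing to a local field.}
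Let $\overline H$ be the Zariski closure of $H$. The finitely many closed sets
$\{g\in\bS:gqg^{-1}\in\overline H\}$, $q\in Q$, cover $\Gamma$, so they cover
$\bS$. As $\bS$ is irreducible, one of them is $\bS$. Thus $\overline H$
contains a non-central conjugacy class, and so $\overline H=\bS$. Since $\bS$
is connected, every finite index subgroup of $H$ is also Zariski dense.

Fix a nontrivial irreducible rational representation
$\bS\to\mathrm{SL}_d(\KK)$. Its kernel is finite, so the image of $P$ is
infinite. By Lemma~\ref{formal}(2) we may replace $\Gamma,H,P$ by their images.
By Burnside's theorem,
\begin{equation}\label{span}
\text{every finite index subgroup of $H$ contains $d^2$ linearly independent matrices.}
\end{equation}
The entries of the elements of $\Gamma$ generate a finitely generated domain.
By the result quoted above, we may regard $\Gamma$ as a subgroup of
$\mathrm{SL}_d(k)$, where $k$ is a local field and $P$ is unbounded. Property
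\eqref{span} still holds over $k$, because it says that certain determinants
are nonzero.

If $V_1,V_2$ are proper subspaces of $k^d$ and $v\ne0$, then
\begin{equation}\label{escape}
Hv\not\subset V_1\cup V_2 .
\end{equation}
Indeed, the identity component $H^0$ of $H$ in the Zariski topology is
irreducible and has finite index. If \eqref{escape} failed, $H^0v$ would lie in
a single $V_j$. But $H^0v$ spans $k^d$ by \eqref{span}.

\smallskip\noindent\emph{Step 2: a singular limit.}
The projective space $\PP(M_d(k))$ of $d\times d$ matrices is compact. Choose
$p_j\in P$ with $\|p_j\|\to\infty$ and $[p_j]\to[b]$. Since $\det p_j=1$, the
nonzero matrix $b$ is singular. After passing to a subsequence,
$[p_i^{-1}b]\to[a]$, where $a$ is again nonzero and singular. Put
\[
\Delta=\PP(\ker a)\cup\PP(\im a)\subset\PP(k^d).
\]
By \eqref{escape}, each point of $\PP(k^d)$ has a compact neighbourhood that
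some element of $H$ moves off $\Delta$. By compactness there are a finite set
$F\subset H$ and a compact set $U\subset\PP(k^d)\setminus\Delta$ such that
\begin{equation}\label{cover}
\text{for every $z\in\PP(k^d)$ there is $f\in F$ with $fz\in U$.}
\end{equation}

\smallskip\noindent\emph{Step 3: disjoint translates.}
Since $U$ is compact, the set
\[
\cO=\{[x]\in\PP(M_d(k)):\ xu\wedge u'\ne0\text{ for all }[u],[u']\in U\}
\]
is open. It contains $[a]$, because $U\cap\Delta=\emptyset$. So
$[p_i^{-1}b]\in\cO$ for all large $i$. For each such $i$, we have
$[p_i^{-1}p_j]\in\cO$ for all sufficiently large $j$. Passing to a subsequence,
we may assume that $[p_i^{-1}p_j]\in\cO$ whenever $i<j$. The sets $p_iU$ are
then pairwise disjoint.

Fix $z_0\in\PP(k^d)$ and let $\Omega_i=\{g\in\Gamma:gz_0\in p_iU\}$. These sets
are pairwise disjoint. Applying \eqref{cover} to $z=p_i^{-1}gz_0$ gives
$f\in F$ with $p_ifp_i^{-1}g\in\Omega_i$. By Lemma~\ref{pingpong}, $F^P$ is
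wide. \qed

\subsection{The acylindrically hyperbolic case}
Fix a non-elementary acylindrical action of $\Gamma$ on a hyperbolic graph
\cite[Theorem 1.2]{Os}. Let $y$ be a vertex and let $\Lambda$ be the limit set.
We use the following standard facts.
\begin{enumerate}
\item[(H1)] $\Lambda$ has no isolated points, and every $\Gamma$-orbit in it is
dense. A loxodromic element $g$ acts on $\Lambda$ with north--south dynamics,
with attracting point $g^+$ and repelling point $g^-$.
\item[(H2)] Every subgroup of $\Gamma$ has bounded orbits, or is virtually
cyclic and contains a loxodromic element, or contains two \emph{independent}
loxodromic elements, that is, two with disjoint pairs of fixed points
\cite[Theorem 1.1]{Os}.
\item[(H3)] For loxodromic $h$, the stabilizer $E(h)$ of $\{h^+,h^-\}$ is
virtually cyclic \cite[Lemma 6.5]{DGO}. Call the translates of $Y=E(h)y$
\emph{axes}; they correspond to the cosets $gE(h)$. For an axis $A$, let
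$\pi_A$ be the nearest point projection to $A$. For axes $A',A''\ne A$, put
$d_A(A',A'')=\diam(\pi_A(A')\cup\pi_A(A''))$. There is $\theta>0$ such that,
for distinct axes $A,A',A''$,
\[
\text{(P0)}\ \ \diam\pi_A(A')\le\theta,\qquad
\text{(P1)}\ \ \min\{d_A(A',A''),\,d_{A'}(A,A'')\}\le\theta .
\]
See \cite[Theorem H]{BBF} and \cite[Section 4.5]{DGO}.
\end{enumerate}

\smallskip\noindent\emph{Step 1: the fixed set in $\Lambda$ of any
$q\notin\Phi(\Gamma)$ has empty interior.}
Suppose $q$ fixes a nonempty open set $O\subset\Lambda$ pointwise. Choose a
loxodromic $g$ with $g^-\in O$. The stabilizer of $g^-$ is virtually cyclic by
(H2). Let $T$ be its normal subgroup of elements that fix some neighbourhood of
$g^-$ in $\Lambda$ pointwise. By (H1), $T\cap\langle g\rangle=1$, so $T$ is
finite. Hence some power $g^m$ with $m>0$ commutes with $q\in T$.

It follows that $q$ fixes
$\bigcup_{j\ge0}g^{mj}O\supset\Lambda\setminus\{g^+\}$ pointwise, so it acts
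trivially on $\Lambda$. The kernel of the action on $\Lambda$ is normal in
$\Gamma$ and lies in $T$. Thus $q\in\Phi(\Gamma)$, a contradiction.

\smallskip\noindent\emph{Step 2: $H$ contains two independent loxodromic
elements.}
By Step 1 and (H1), there is a loxodromic $g$ with $qg^-\ne g^-$ for all
$q\in Q$. The Gromov products $(qg^{-j}y\mid g^{-j}y)_y$, for $q\in Q$ and
$j\ge0$, are then bounded. Given $a\in\Gamma$, choose $q_j\in Q$ with
$ag^jq_jg^{-j}a^{-1}\in H$, and let $y_j=g^jq_jg^{-j}y$. Then
\[
(y_j\mid g^jy)_y=d(y,g^jy)-(q_jg^{-j}y\mid g^{-j}y)_y\longrightarrow\infty .
\]
So the points $ay_j$, which lie in the $H$-orbit of $ay$, converge to $ag^+$.
The limit set of $H$ therefore contains the infinite set $\Gamma g^+$. The
claim follows from (H2).

\smallskip\noindent\emph{Step 3: choosing axes.}
Let $h_1,h_2\in H$ be independent loxodromic elements. The group
$E(h_1)\cap E(h_2)$ is finite. So for some $h\in\{h_1,h_2\}$, the set $P$ meets
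infinitely many left cosets of $E(h)$. Use (H3) for this $h$, and choose
$p_i\in P$ such that the axes $Y_i=p_iY$ are distinct. We claim that, after
passing to a subsequence,
\begin{equation}\label{ramsey}
d_{Y_i}(Y_j,Y_k)\le2\theta\quad\text{and}\quad d_{Y_k}(Y_i,Y_j)\le2\theta
\qquad\text{for all }i<j<k .
\end{equation}
By Ramsey's theorem we may assume that each of the two inequalities either
holds for all triples or fails for all triples. Suppose the first always fails.
Then $d_{Y_1}(Y_2,Y_3)$ and $d_{Y_1}(Y_2,Y_4)$ exceed $\theta$. By (P1),
$d_{Y_2}(Y_1,Y_3)$ and $d_{Y_2}(Y_1,Y_4)$ are at most $\theta$. So
$d_{Y_2}(Y_3,Y_4)\le2\theta$, a contradiction. The second inequality is handled
in the same way, with the order of $1,2,3,4$ reversed.

By \eqref{ramsey} and (P0), each of the sets
\[
Z_i^-=\bigcup_{j<i}\pi_{Y_i}(Y_j),\qquad Z_i^+=\bigcup_{j>i}\pi_{Y_i}(Y_j)
\]
has diameter at most $2\theta$.

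\smallskip\noindent\emph{Step 4: disjoint sets.}
Let $\Omega_i$ be the set of $g\in\Gamma$ such that either $gY=Y_i$, or
$gY\ne Y_i$ and $d_{Y_i}(gY,Y_j)>\theta$ for all $j\ne i$. Suppose
$g\in\Omega_i\cap\Omega_j$ with $i\ne j$. If $gY\in\{Y_i,Y_j\}$, this
contradicts (P0). Otherwise it contradicts (P1). So the sets $\Omega_i$ are
pairwise disjoint.

Choose $m>0$ such that $h^m$ has stable translation length greater than
$4\theta$, and put $F=\{1,h^m,h^{2m}\}$. Fix $i$ and $g\in\Gamma$. If $gY=Y_i$,
then $g\in\Omega_i$. Otherwise pick $z\in\pi_{Y_i}(gY)$ and let
$x=p_ih^mp_i^{-1}$, which preserves $Y_i$. The points $z,xz,x^2z$ are pairwise
more than $4\theta$ apart. So at most one of them is within $\theta$ of
$Z_i^-$, and at most one is within $\theta$ of $Z_i^+$. Hence for some
$t\in\{0,1,2\}$ the point $x^tz\in\pi_{Y_i}(x^tgY)$ is more than $\theta$ from
both sets. This gives $x^tg\in\Omega_i$. By Lemma~\ref{pingpong}, $F^P$ is
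wide. This completes the proof of Proposition~\ref{key}. \qed

\section{From wide sets to a growth gap}\label{s:count}

For a countable group $G$, the set of subgroups is a compact metrizable
subspace of $\{0,1\}^G$. Here $H_j\to H$ means that, for each $g\in G$ and all
large $j$, we have $g\in H_j$ if and only if $g\in H$. The next theorem applies
to any group with a geometric action.

\begin{theorem}\label{count}
Let $G$ act geometrically. Let $K_1,\dots,K_n$, $n\ge1$, be subgroups with
$\delta_{K_i}<\delta_G$. Let $\cU$ be a closed, conjugation invariant set of
subgroups of $G$. Assume:
\begin{enumerate}
\item[$(*)$] if $H\in\cU$, and $P\subset G$ meets infinitely many left cosets
of each $K_i$, then $F^P$ is wide for some finite $F\subset H$.
\end{enumerate}
Then there is $\kappa>0$ such that $\delta_{H\bs G}\le\delta_G-\kappa$ for all
$H\in\cU$.
\end{theorem}

\begin{proof}
Write $\delta=\delta_G$, and put $M(\ell)=e^{\delta(\ell+2D)+1}$.

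\smallskip\noindent\emph{Step 1: an exceptional set.}
Choose $\eta>0$ and $\beta$ with
\[
\eta\delta+(1+\eta)\max_i\delta_{K_i}<\beta<\delta .
\]
Let $\cB$ be the set of elements $g=uc$ with $c\in\bigcup_iK_i$ and
$|u|\le\eta|g|$. If $|g|\le r$, then $|u|\le\eta r$ and $|c|\le(1+\eta)r$.
Hence $\delta_{\cB}<\beta$, and we can fix an integer $L_0\ge1$ with
\begin{equation}\label{tail}
\sum_{j\ge L_0}e^{-\beta j}\,\#\big(\cB\cap B(j+2D)\big)\le\frac12 .
\end{equation}
Each coset $uK_i$ has only finitely many elements outside $\cB$. So an infinite
subset of $G\setminus\cB$ meets infinitely many left cosets of each $K_i$.

\smallskip\noindent\emph{Step 2: a local alternative.}
Call a finite or infinite sequence $p_0,p_1,\dots$ in $G$ a \emph{track} if
\[
j-i-2D\le|p_i^{-1}p_j|\le j-i+2D\qquad\text{for all }i\le j .
\]
We claim that there is an integer $L\ge L_0$ such that, for every $H\in\cU$ and
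every track $p_0,\dots,p_L$, at least one of the following holds.
\begin{enumerate}
\item[(I)] $p_0^{-1}p_j\in\cB$ for some $j$ with $L_0\le j\le L$.
\item[(II)] For some $\ell\in[0,L]$, the set
$H\cap\bigcup_{j=0}^Lp_jB(\ell)p_j^{-1}$ contains an $M(\ell)$-expanding set.
\end{enumerate}

Suppose not. For each $L\ge L_0$, take a counterexample consisting of a
subgroup $H_L$ and a track $(p_{L,j})_{0\le j\le L}$. Translating the track and
conjugating the subgroup, we may assume that $p_{L,0}=1$. Then $p_{L,j}$ lies
in the finite set $B(j+2D)$. Pass to a subsequence of values of $L$ along which
$H_L\to H\in\cU$ and, for each $j$, the element $p_{L,j}$ is eventually equal
to some $p_j$. Then $|p_j|\to\infty$, and $p_j\notin\cB$ for $j\ge L_0$.

Choose an infinite set $J$ of indices $j\ge L_0$ along which $p_j^{-1}Hp_j$
converges to some $H'\in\cU$. By Step 1, $(*)$ applies to $H'$ and
$P=\{p_j:j\in J\}$. It gives a finite $F\subset H'$ with $F^P$ wide. For all
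but finitely many $j\in J$ we have $p_jFp_j^{-1}\subset H$. So $F^P\cap H$ is
wide, by Lemma~\ref{formal}(3).

Choose $\ell$ with $F\subset B(\ell)$, and then an $M(\ell)$-expanding set
$W\subset F^P\cap H$. For large $L$ in our subsequence we have $\ell\le L$ and
$W\subset H_L$, and $p_{L,j}=p_j$ for the finitely many $j$ needed to write the
elements of $W$. So (II) holds for the $L$-th counterexample. This
contradiction proves the claim.

Put $\lambda=1/(4\,\#B(L+2D))$, and choose $\epsilon>0$ with
\[
\beta':=\beta+\epsilon\log(1/\lambda)<\delta .
\]
None of these constants depends on a member of $\cU$. From now on, fix
$H\in\cU$.

\smallskip\noindent\emph{Step 3: cutting geodesics into blocks.}
For each $g\in G$, choose a unit speed geodesic $\gamma$ from $o$ to $go$, and
put $m=\lfloor|g|\rfloor$. Choose $p_0=1,p_1,\dots,p_m\in G$ with
$d(p_io,\gamma(i))\le D$. This is a track, and
\begin{equation}\label{ends}
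|p_i|\le i+D,\qquad|p_i^{-1}g|\le|g|-i+D .
\end{equation}
Start at $i=0$. While $i+L\le m$, apply Step 2 to $p_i,\dots,p_{i+L}$.
\begin{itemize}
\item If (I) holds, choose $j\in[L_0,L]$ with $p_i^{-1}p_{i+j}\in\cB$. Call
$[i,i+j]$ a block of type I, and replace $i$ by $i+j$.
\item Otherwise (II) holds. Call $[i,i+L]$ a block of type II, and replace $i$
by $i+L$.
\end{itemize}
When the process stops, the \emph{remainder} $p_i^{-1}g$ lies in $B(L+D)$. Let
$k(g)$ be the number of blocks of type II.

\smallskip\noindent\emph{Step 4: elements with few blocks of type II.}
Encode a block of type I by the letter $(\mathrm I,j,p_i^{-1}p_{i+j})$, with
weight $e^{-\beta j}$. Encode a block of type II by the letter
$(\mathrm{II},p_i^{-1}p_{i+L})$, with weight $\lambda$. By \eqref{tail}, the
total weight of all possible letters is at most $\frac12+\frac14$. Give a word
the product of the weights of its letters. The total weight of all finite words
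is then at most $4$.

An element $g$ is determined by its word and its remainder. If $|g|\le r$ and
$k(g)\le\epsilon r$, its word has weight at least
$e^{-\beta r}\lambda^{\epsilon r}=e^{-\beta'r}$. Therefore
\begin{equation}\label{few}
\#\{g\in B(r):k(g)\le\epsilon r\}\le4\,\#B(L+D)\,e^{\beta'r}.
\end{equation}

\smallskip\noindent\emph{Step 5: elements with many blocks of type II.}
Let $g\in B(r)$ with $k=k(g)>\epsilon r$. List its blocks of type II from left
to right. For the $t$-th block, let $\ell_t\le L$ and $W_t\subset H$ be the
number and the $M(\ell_t)$-expanding set given by (II). The set
\[
\Sigma=W_1W_2\cdots W_k\,g\subset Hg
\]
has at least $\prod_tM(\ell_t)$ elements. Every $x\in\Sigma$ can be written as
\[
x=p_{i_1}\,f_1\,(p_{i_1}^{-1}p_{i_2})\,f_2\cdots
(p_{i_{k-1}}^{-1}p_{i_k})\,f_k\,(p_{i_k}^{-1}g)
\]
with $i_1\le\dots\le i_k$ and $|f_t|\le\ell_t$. The track inequality and
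\eqref{ends} give
\[
|x|\le|g|+\sum_{t=1}^k(\ell_t+2D).
\]
Let $s>\delta$ satisfy $(s-\delta)(L+2D)\le\frac12$. Then
\[
\sum_{x\in Hg}e^{-s|x|}\ \ge\ e^{-sr}\prod_{t=1}^kM(\ell_t)e^{-s(\ell_t+2D)}
\ \ge\ e^{-sr+k/2}\ \ge\ e^{-(s-\epsilon/2)r}.
\]
The series $\Theta(s)=\sum_{x\in G}e^{-s|x|}$ converges, and distinct cosets
are disjoint. So at most $\Theta(s)e^{(s-\epsilon/2)r}$ cosets of $H$ contain
an element $g\in B(r)$ with $k(g)>\epsilon r$.

Together with \eqref{few}, this gives
$\delta_{H\bs G}\le\max\{\beta',s-\epsilon/2\}$. Letting $s$ decrease to
$\delta$ proves the theorem, with $\kappa=\min\{\delta-\beta',\epsilon/2\}$.
\end{proof}

\section{Proofs of the remaining results}

We use two immediate facts. First, if $K\le G$ and $N\normal G$ have finite
intersection, then
\begin{equation}\label{inject}
\delta_K\le\delta_{G/N},
\end{equation}
because each coset of $N$ contains at most $\#(K\cap N)$ elements of $K$.
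Second, commensurable subgroups of $G$ have the same exponent.

\begin{proof}[Proof of Theorem~\ref{C}]
(i)$\Rightarrow$(ii) holds because $G_i$ is infinite. (ii)$\Rightarrow$(iii)
follows from \eqref{inject}. (iv)$\Rightarrow$(i) holds because an infinite
normal subgroup contains some $q\notin\prod_i\Phi(G_i)$ and is confined by
$\{q\}$.

For (iii)$\Rightarrow$(iv), let $\cU$ be the set of subgroups confined by $Q$.
It is conjugation invariant. It is closed, because each condition
$H\cap gQg^{-1}\ne\emptyset$ involves only finitely many elements of $G$. By
Theorem~\ref{count}, it suffices to check $(*)$.

Let $\chi_i\colon G\to G_i$ be the projection, so that $K_i=\ker\chi_i$. Put
$Q_i=\chi_i(Q)\setminus\Phi(G_i)$, and let $H\in\cU$. We claim that $\chi_i(H)$
is confined by $Q_i$ for some $i$. If not, choose for every $i$ an element
$g_i\in G_i$ with $\chi_i(H)\cap g_iQ_ig_i^{-1}=\emptyset$. Let
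$g=(g_1,\dots,g_n)$, and take $q\in Q$ with $gqg^{-1}\in H$. Then
$\chi_i(q)\in\Phi(G_i)$ for every $i$, contrary to the hypothesis on $Q$.

Fix such an $i$. If $P$ meets infinitely many cosets of $K_i$, then $\chi_i(P)$
is infinite. By Proposition~\ref{key} there is a finite $F\subset H$ such that
$\chi_i(F^P)$ is wide. By Lemma~\ref{formal}(2), $F^P$ is wide.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
By Proposition~\ref{key}, the group $G$ contains a $2$-expanding set $W$. Since
$\#W^k\ge2^k$, we have $\delta_G>0$. This is condition (iii) of
Theorem~\ref{C} for $n=1$.
\end{proof}

Now let $G\in\cC$. Fix a finite index subgroup $G'\normal G$ and surjections
$\chi_i\colon G'\to G_i$, $1\le i\le n$, onto basic groups, with
$\bigcap_i\ker\chi_i=1$. For $N\normal G$ put
\[
I(N)=\{i:\chi_i(N\cap G')\text{ is infinite}\},\qquad
K(N)=\{g\in G':\chi_i(g)=1\text{ for all }i\in I(N)\}.
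\]
The set $I(N)$ is empty if and only if $N$ is finite.

\begin{lemma}\label{commensurable}
The group $K(N)\cap N$ is finite, and $K(N)$ is commensurable with $C_G(N)$.
\end{lemma}

\begin{proof}
Write $I=I(N)$, $K=K(N)$, $C=C_G(N)$ and $N'=N\cap G'$. The group
$K\cap N=K\cap N'$ has finite image under every $\chi_i$, so it is finite.

For $i\in I$, the group $\chi_i(C\cap G')$ centralizes the infinite normal
subgroup $\chi_i(N')$. It is finite by Corollary~\ref{comm}. Hence $K\cap C$
has finite index in $C$.

It remains to show that $K\cap C$ has finite index in $K$. Let $C'=C_{G'}(N')$,
which is normal in $G$. An element $g\in K$ lies in $C'$ as soon as $\chi_i(g)$
centralizes the finite normal subgroup $\chi_i(N')$ for every $i\notin I$. So
$K\cap C'$ has finite index in $K$.

The group $C'\cap N$ is the centre of $N'$. Its image in each $G_i$ is abelian
and normal, hence finite by Corollary~\ref{comm}. So $C'\cap N$ is finite. It
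contains $[C',N]$, so each element of $N$ has finitely many $C'$-conjugates,
and therefore commutes with a finite index subgroup of $C'$. Applying this to
representatives of the finitely many cosets of $N'$ in $N$ shows that
$C'\cap C$ has finite index in $C'$. Hence $K\cap C$ has finite index in $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $K=K(N)$. By Lemma~\ref{commensurable}, $\delta_K=\delta_{C_G(N)}$. If
$\delta_K=\delta_G$, then $\delta_{G/N}=\delta_G$ by \eqref{inject}.

Suppose $\delta_K<\delta_G$. We check $(*)$ for $\cU=\{N\}$ and the single
subgroup $K$. Let $P$ meet infinitely many left cosets of $K$. For some
$t\in G$, so does $P'=t^{-1}P\cap G'$. Then $\chi_i(P')$ is infinite for some
$i\in I(N)$. Apply Proposition~\ref{key} to the infinite normal subgroup
$\chi_i(N\cap G')$ of $G_i$. It gives a finite $F\subset N\cap G'$ such that
$\chi_i(F^{P'})$ is wide. By Lemma~\ref{formal}(1) and (2), the set
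$F^P\supset tF^{P'}t^{-1}$ is wide in $G$. Theorem~\ref{count} now gives
$\delta_{G/N}<\delta_G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{E}]
Choose $N_1,\dots,N_m\normal G$ such that $I(N_1),\dots,I(N_m)$ are the
distinct minimal members of $\{I(N):N\normal G\text{ infinite}\}$. Every
infinite $N\normal G$ satisfies $K(N)\le K(N_j)$ for some $j$. By
Theorem~\ref{B} and Lemma~\ref{commensurable}, it is therefore enough to find a
generating set for which $\delta_{G/N_j}<\delta_G$ for all $j$.

For $j\ne l$, the set $I(N_j\cap N_l)$ is a proper subset of $I(N_j)$, so
$N_j\cap N_l$ is finite. Hence each element of $N_l$ commutes with a finite
index subgroup of $N_j$. Every finite index subgroup of $N_j$ is wide, by
Proposition~\ref{key} and Lemma~\ref{formal}. So we can choose successively
finite symmetric $2$-expanding sets $W_j\subset N_j$, each containing $1$ and
commuting elementwise with the earlier ones.

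Let $S_0\ni1$ be a finite symmetric generating set of $G$. Put
$W=W_1\cdots W_m$ and $S=WS_0W$. This is a finite symmetric generating set, and
its ball of radius $k$ is $S^k$. Fix $j$. Then $S=W_jS'W_j$ for a finite set
$S'$, so $S$ and $S'$ have the same image in $G/N_j$. Every coset of $N_j$ that
meets $S^k$ therefore contains a product $s_1\cdots s_k$ with all $s_i\in S'$.
It then contains the set
\[
W_js_1W_js_2\cdots W_js_k\subset S^k ,
\]
which has at least $2^k$ elements. Hence
$\delta_G\ge\delta_{G/N_j}+\log2$.
\end{proof}

Finally, we show that Theorem~\ref{B} and Corollary~\ref{E} apply to the linear
groups mentioned in the introduction.

\begin{lemma}\label{linearC}
An infinite finitely generated linear group $G$ with no infinite solvable
normal subgroup belongs to $\cC$.
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the Zariski closure of $G$ over an algebraically closed
field, and let $\mathbf G^0$ be its identity component. Dividing $\mathbf G^0$
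by its radical and passing to the adjoint group gives a surjection
$\mathbf G^0\to\bS_1\times\dots\times\bS_n$ onto a product of connected simple
algebraic groups. Its kernel $\mathbf R$ is solvable and normal in $\mathbf G$,
so $G\cap\mathbf R$ is finite. By Malcev's theorem $G$ is residually finite. So
it has a finite index normal subgroup $G'\le\mathbf G^0$ with
$G'\cap\mathbf R=1$. This subgroup is finitely generated and Zariski dense in
$\mathbf G^0$. Its images in the groups $\bS_i$ are therefore basic, and $G'$
is a subdirect product of them.
\end{proof}

\end{document}
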